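\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}

\newcommand\FF{\mathbb{F}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\VV{\mathbb{V}}
\newcommand\Qlbar{\overline{\mathbb{Q}}_\ell}
\newcommand\bR{\mathbf{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cH{\mathcal{H}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newcommand\fo{\mathfrak{o}}
\newcommand\fB{\mathfrak{B}}
\newcommand\Rep{\textup{Rep}}
\newcommand\Hom{\textup{Hom}}
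\newcommand\Cyc{\textup{Cyc}}
\newcommand\Ch{\textup{Ch}}
\newcommand\ch{\textup{ch}}
\newcommand\Wh{\textup{Wh}}
\newcommand\Mod{\textup{-Mod}}
\newcommand\isom{\stackrel{\sim}{\to}}
\newcommand\bs{\backslash}
\newcommand\om{\omega}
\newcommand\Om{\Omega}
\renewcommand\a{\alpha}
\renewcommand\b{\beta}
\renewcommand\L{\Lambda}
\newcommand\D{\Delta}

\title{Endoscopy for depth zero representations of Kac--Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a complete split Kac--Moody group over a finite field of characteristic $p$. We prove a Jordan decomposition for its smooth representations of depth zero. The category with a fixed semisimple parameter is equivalent to a product of equivariant unipotent categories for forms of an endoscopic Kac--Moody datum, whose rank may be infinite. The coefficients may be $\ell$-adic, integral or modular, for any $\ell\ne p$. Split simply connected groups over nonarchimedean local fields are also covered. As an application, the depth zero category in characteristic zero is described by explicit Hecke algebras of Coxeter groups, extended by groups of diagram automorphisms.
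\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Jordan decomposition}
An irreducible representation of a finite reductive group has a semisimple parameter. Lusztig \cite{L-book} showed that those with a given parameter are governed by the unipotent representations of an endoscopic group. Lusztig and Yun \cite{LY} explained this by an equivalence of Hecke categories. Eteve \cite{E-Jordan} obtained an integral version by taking the categorical trace of Frobenius.

Hecke categories and their endoscopic equivalences exist beyond finite type \cite{DLYZ,Sa}. The question addressed here is what Jordan decomposition says about representations when the Weyl group is infinite.

\subsection{Kac--Moody groups}
Let $G$ be a complete split Kac--Moody group over $\FF_q$, with torus $T$ and Weyl group $(W,S)$. It is locally compact and totally disconnected. Each $I\subset S$ generating a finite group gives a compact open subgroup $P_I$ with pro-$p$ radical $U_I$. A smooth representation has \emph{depth zero} if it is generated by its invariants under the various $U_I$. We take coefficients in $\Qlbar$, $\overline\ZZ_\ell$ or $\overline\FF_\ell$, where $\ell\nmid q$.

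Let $\fo$ be a $W$-orbit of rank one character sheaves on $T$ stable under the Frobenius $F$, and let $\chi\in\fo$. The real roots on whose coroots $\chi$ is trivial define an endoscopic Kac--Moody datum $H$. Among the elements of $W$ that preserve the positive roots of $H$, let $\Om$ be the group of those fixing $\chi$, and let $\fB$ be the set of those sending $F\chi$ to $\chi$. An element $\b\in\fB$ of finite order defines a quasi-split form of $H$. It has a category $\Rep^u(H,\b)$ of unipotent representations (\S\ref{ss:unip}), on which the centralizer $\Om_\b$ of $\b$ in $\Om$ acts.

\begin{theorem}[see Theorem \ref{th:main}]\label{th:intro}
The category of depth zero representations of $G$ is a product of categories $\Rep^{\fo}(G)$, and there are equivalences of abelian categories
\[
\Rep^{\fo}(G)\cong\prod_{\b}\Rep^u(H,\b)^{\Om_\b}.
\]
Here $\b$ runs over the $\Om$-conjugacy classes of elements of finite order in $\fB$.
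\end{theorem}

There is no hypothesis on the generalized Cartan matrix, on $q$, or on $\ell\nmid q$. The simple roots need not be linearly independent, so the theorem also applies to split simply connected groups over a local field with residue field $\FF_q$. In indefinite type $H$ can have infinitely many simple roots, and $\Om$ can contain a nonabelian free group (Example \ref{ex:free}).

\subsection{Remarks on the proof}
A depth zero representation amounts to a compatible family of representations of the finite groups $P_I/U_I$ (Theorem \ref{th:loc}). One would like to apply the finite Jordan decomposition to each member of the family. There are two difficulties.

First, the finite equivalences must be compatible along all chains of inclusions. Otherwise the action of $\Om$ is determined only up to a cocycle. We realize every category involved as a full subcategory of one category of bimodules, and representations as cyclic functors on it (Proposition \ref{p:cyc}). Harish-Chandra restriction then becomes restriction of functors.

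Second, the parahoric subgroups of $G$ and $H$ do not correspond. A chamber for $H$ is a union of chambers for $G$, possibly infinitely many. We unfold the family over this larger chamber (Lemma \ref{l:unfold}). The extra walls are then removed using convexity of the Tits cone (Lemma \ref{l:cofinal}).

\subsection{Application to Hecke algebras}
In characteristic zero the unipotent side can be computed.

\begin{theorem}[see Theorem \ref{th:Hecke}]
Over $\Qlbar$, the depth zero category of $G$ is a product of module categories over algebras $\mathbf H_J\rtimes\Gamma$. Here $\mathbf H_J$ is the Iwahori--Hecke algebra of a Coxeter group with Lusztig's unipotent parameters, and the group $\Gamma$ permutes its generators. The factors are indexed by conjugacy classes of cuspidal unipotent pairs for the forms $(H,\b)$.
\end{theorem}

\subsection{Connection to earlier work}
For finite $W$, Theorem \ref{th:intro} is essentially the Jordan decomposition of \cite{E-Jordan}. That result uses a slightly different disconnected group and excludes torsion primes, and it extends the Morita equivalence of Bonnaf\'e--Rouquier \cite{BoR}. The contribution of this paper is the case of infinite $W$. Section \ref{s:finite} follows Eteve's method and rests on theorems of Eteve and Zhu \cite{E-trace,E-tilt,Z}. The Whittaker normalization and the argument for full faithfulness are adapted from \cite{BY,LY}.

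For $p$-adic groups, coefficient systems on the building were studied in \cite{SS,MS,Wa}. The decomposition by semisimple parameters is due to Lanard \cite{Lan}. The idea of gluing finite Morita equivalences along the building is due to Dat \cite{Dat}, who treated $\mathrm{GL}_n$. Depth zero Hecke algebras were described up to a $2$-cocycle in \cite{Mo,AFMO}, and Ohara \cite{O} compared their parameters with the unipotent ones of \cite{L-padic}. For Kac--Moody groups, cosheaves on the Davis building were introduced in \cite{HR}. Section \ref{s:depth} is a version of these localization results in the form we need.

Theorem \ref{th:intro} is a reduction to the unipotent case. It does not determine the simple unipotent modules in characteristic $\ell$, and we do not treat non-split $G$ or positive depth.

\subsection{Notation and conventions}
Let $k=\overline\FF_q$ have characteristic $p$, let $\ell\neq p$, and let $\L$ be one of $\Qlbar$, $\overline\ZZ_\ell$, $\overline\FF_\ell$. Representations are on arbitrary $\L$-modules. Fix a nontrivial character $\FF_q\to\L^\times$.

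Suppose categories $\cC_J$ are indexed by a poset, with transitive restriction functors $\cC_{J'}\to\cC_J$ for $J\le J'$. An object of $\lim_J\cC_J$ is a family $V_J\in\cC_J$ with transitive isomorphisms between $V_J$ and the restriction of $V_{J'}$. For finite reductive groups the restriction functors are always the Harish-Chandra restrictions. We write $\cC^\Om$ for the category of $\Om$-equivariant objects in $\cC$.

A set of simple reflections or simple roots is \emph{spherical} if the corresponding group is finite. The longest element of that group is denoted by $w_I$.

\section{Depth zero representations}\label{s:depth}
This section recovers a depth zero representation from its invariants. We use the standard facts on Tits systems in \cite{AB}.

\subsection{The groups}\label{ss:groups}
Let $G$ be a topological group with a Tits system $(B,N)$ and Weyl group $(W,S)$, with $S$ finite. For spherical $I$ we assume:
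\begin{enumerate}
\item $P_I=BW_IB$ is compact and open, and has an open normal pro-$p$ subgroup $U_I\subset B$.
\item $P_I/U_I$ is a finite reductive group in characteristic $p$, with Borel subgroup $B/U_I$.
\item For $K\subset I$, the group $U_K/U_I$ is the unipotent radical of $P_K/U_I$.
\end{enumerate}
The index $q_w=[BwB:B]$ is then a power of $p$, and it is multiplicative when lengths add. Let $\Rep^0(G)$ be the category of smooth representations $V$ generated by the $V^{U_I}$.

Let $\cP$ be the set of cosets $x=gP_I$ with $I$ spherical, ordered by inclusion. Put $P_x=gP_Ig^{-1}$ and $U_x=gU_Ig^{-1}$. Then $x\le y$ if and only if $P_x\subset P_y$, and in that case $U_y\subset U_x$. Let $e_x$ denote averaging over $U_x$.

\begin{lemma}\label{l:inter}
For $y,x\in\cP$ there is $y'\le y$ such that $(P_x\cap P_y)U_y=P_{y'}$ and $(U_x\cap P_y)U_y=U_{y'}$.
\end{lemma}
\begin{proof}
Write ${}^vB=vBv^{-1}$. We first show that
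\begin{equation}\label{eq:onto}
B=U_I(B\cap{}^vB)\quad\text{if $v$ is minimal in $W_Iv$.}
\end{equation}
Since $\ell(w_Iv)=\ell(w_I)+\ell(v)$, the group ${}^{w_I}B\cap{}^vB$ lies in $B\cap{}^vB$ with index $q_{w_I}$. Also $U_I\subset{}^{w_I}B$. So the image of $B\cap{}^vB$ in $B/U_I$ has order divisible by $q_{w_I}$, which is the $p$-part of $|B/U_I|$. Its index is a power of $p$, and \eqref{eq:onto} follows.

We may take $y=P_I$ and $x=wP_J$, with $w$ minimal in $W_IwW_J$. Let $K=I\cap wJw^{-1}$. The group $P_x\cap P_y$ stabilizes the projection of the residue $x$ to $y$, so it lies in $P_K$. It contains $B\cap{}^wB$ and lifts of $W_K$. Hence $(P_x\cap P_y)U_I=P_K$ by \eqref{eq:onto}.

The image of $U_x\cap P_I$ in $P_K/U_I$ is therefore a normal $p$-subgroup. So it lies in $U_K/U_I$, which has order $q_u$ for $u=w_Kw_I$. For $v\in\{1,u\}$, the element $w^{-1}v$ is minimal in $W_Jw^{-1}v$ and has length $\ell(w)+\ell(v)$. By \eqref{eq:onto} for $J$, conjugated by $w$, we get $[U_x:U_x\cap{}^vB]=q_wq_v$. Both ${}^vB$ lie between $U_I$ and $P_I$. Thus $[U_x\cap P_I:U_x\cap U_I]\ge q_u$, and the image is all of $U_K/U_I$.
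\end{proof}

\begin{theorem}\label{th:loc}
The functor $V\mapsto(V^{U_I})_I$ is an equivalence
\[
\Rep^0(G)\isom\lim_{I\ \textup{spherical}}\Rep(P_I/U_I).
\]
Moreover $\Rep^0(G)$ is closed under subquotients and extensions in the category of smooth representations.
\end{theorem}

The proof takes up the rest of this section.

\subsection{A filtration of the building}\label{ss:sweep}
The realization $|\cP|$ is locally finite and has a complete $G$-invariant CAT(0) metric \cite{Da}. For a point $m$, let $t(m)$ be the least vertex of the open simplex containing $m$. The stabilizer of $m$ is $P_{t(m)}$, and $t(m')\le t(m)$ for $m'$ near $m$. The set $K_x=\{m\mid t(m)\ge x\}$ is the fixed point set of $P_x$, so it is closed and convex.

Let $Z\subset|\cP|$ be closed and convex, with a base point $z_0$. Put $\cQ(Z)=\{x\mid K_x\cap Z\ne\varnothing\}$. For $x\in\cQ(Z)$, let $m(x)$ be the point of $K_x\cap Z$ nearest to $z_0$. Let $r(x)$ be its distance from $z_0$, and put $x^+=t(m(x))$. Then $x\le x^+$ and $m(x^+)=m(x)$. If $x'\le x$, then either $r(x')<r(x)$ or $m(x')=m(x)$.

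List the elements with $y^+=y$ as $y_0,y_1,\dots$ in order of nondecreasing $r$, so that $y_0=t(z_0)$. Let $\cQ_n=\{x\mid x^+\in\{y_0,\dots,y_n\}\}$. These sets are downward closed and exhaust $\cQ(Z)$. We have $\cQ_0=\cP_{\le y_0}$. For $y=y_n$ with $n\ge1$,
\begin{equation}\label{eq:union}
\cQ_n=\cQ_{n-1}\cup\cP_{\le y},\qquad \cD_y:=\cQ_{n-1}\cap\cP_{\le y}=\{x\le y\mid r(x)<r(y)\}.
\end{equation}

\begin{lemma}\label{l:desc}
Let $y=y_n$ with $n\ge1$.
\begin{enumerate}
\item $\cD_y=\cQ(Z')$ for a closed convex set $Z'$.
\item For $x\in\cQ_{n-1}$ there is $x'\in\cD_y$ with $U_{x'}\subset(U_x\cap P_y)U_y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m=m(y)$, and choose a closed ball $O$ around $m$ on which $t\le y$. For $x\in\cQ_{n-1}$ we have $m(x)\ne m$ and $r(x)\le r(y)$. By the CAT(0) inequality, the interior points of the geodesic $[m,m(x)]\subset Z$ are at distance less than $r(y)$ from $z_0$.

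(1) If $x\in\cD_y$, this geodesic lies in $K_x$. Since $\cD_y$ is finite, we may take for $Z'$ the intersection of $Z\cap O$ with the closed ball of radius $r(y)-\delta$ around $z_0$, for small $\delta>0$.

(2) Since $U_{x^+}\subset U_x$, we may assume $x=x^+$. Let $x'=t(m')$ for an interior point $m'\in O$ of the geodesic. Then $x'\in\cD_y$. The group $P_x\cap P_y$ fixes the geodesic, so $P_{x'}\supset(P_x\cap P_y)U_y$. In the notation of Lemma \ref{l:inter} this says $y'\le x'$. Hence $U_{x'}\subset U_{y'}$.
\end{proof}

An object $\mathcal V$ of $\lim_I\Rep(P_I/U_I)$ defines an equivariant diagram $x\mapsto V_x$ on $\cP$, with $V_x=V_y^{U_x}$ for $x\le y$. For $\cQ\subset\cP$, write $\mathcal V(\cQ)$ for its colimit over $\cQ$. By \eqref{eq:union}, $\mathcal V(\cQ_n)$ is the pushout of
\begin{equation}\label{eq:push}
\mathcal V(\cQ_{n-1})\leftarrow\mathcal V(\cD_y)\to V_y .
\end{equation}

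\begin{lemma}\label{l:inj}
Let $V$ be a smooth representation of a subgroup of $G$ containing $P_x$ for all $x\in\cQ(Z)$, and put $V_x=V^{U_x}$. Then $\mathcal V(\cQ(Z))\to V$ is injective.
\end{lemma}
\begin{proof}
We prove this for $\cQ_n$ by induction, the case $n=0$ being clear. Let $a\in\mathcal V(\cQ_{n-1})\subset V$ and $v\in V_y$ satisfy $a+v=0$. For $x\in\cQ_{n-1}$, the elements of $e_yV_x$ are fixed by $(U_x\cap P_y)U_y$. By Lemma \ref{l:desc}(2), $v=-e_ya$ comes from $\mathcal V(\cD_y)$. So in the pushout \eqref{eq:push}, the pair $(a,v)$ equals an element of $\mathcal V(\cQ_{n-1})$ with image zero in $V$. That element vanishes by induction.
\end{proof}

\subsection{Proof of Theorem \ref{th:loc}}
The functor has the left adjoint $\mathcal V\mapsto\mathcal V(\cP)$. By Lemma \ref{l:inj} with $Z=|\cP|$, the counit is injective. It is therefore an isomorphism on $\Rep^0(G)$.

For the unit, fix $z\in\cP$. Take $Z=|\cP|$, and let $z_0$ be the vertex $z$. Lemmas \ref{l:desc}(1) and \ref{l:inj}, applied to the representation $V_y$ of $P_y$, show that $\mathcal V(\cD_y)\to V_y$ is injective. By \eqref{eq:push}, each map $\mathcal V(\cQ_{n-1})\to\mathcal V(\cQ_n)$ is injective. So $V_z$ embeds in $\mathcal V(\cP)$.

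For $v\in V_{y_n}$ with $n\ge1$, let $v'$ be its average over $U_z\cap P_{y_n}$. Then $e_zv=e_zv'$, and $v'\in\mathcal V(\cQ_{n-1})$ by Lemma \ref{l:desc}(2). By induction, $e_z\mathcal V(\cP)=V_z$. This proves the equivalence.

Closure under quotients and extensions follows from the exactness of taking $U_I$-invariants. Let $V'\subset V\in\Rep^0(G)$, and let $V''$ be generated by the $(V')^{U_I}$. The map $V/V''\to V/V'$ in $\Rep^0(G)$ is an isomorphism on all $U_I$-invariants. It is thus an isomorphism, and $V'=V''$. \qed

\section{Finite reductive groups and Soergel bimodules}\label{s:finite}
Here we describe the representations of a finite reductive group in terms of bimodules, compatibly with all its standard Levi subgroups.

\subsection{Bimodules}\label{ss:bimod}
Let $T$ be a torus over $k$ with cocharacter lattice $Y$. Let $\Ch(T)$ be the group of characters of its tame fundamental group that take values in $\L^\times$ and have finite order invertible in $\L$.

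For $\chi\in\Ch(T)$, let $R_\chi$ be the completed group algebra at $\chi$, as in \cite{E-trace}. It is a local domain, flat over $\L$. A topological generator of the tame fundamental group of $\mathbb G_m$ gives an embedding $y\mapsto e^y$ of $Y$ into $R_\chi^\times$. The element $e^y-1$ is a non-unit exactly when $\chi\circ y$ is trivial.

Fix a finite set $\fo\subset\Ch(T)$, and put $\bR=\bigoplus_{\chi\in\fo}R_\chi$, with idempotents $1_\chi$. A bijective endomorphism $a$ of $T$ preserving $\fo$ acts on $\bR$. Let $\bR_a=\bR[a]$ be the bimodule with $[a]r=a(r)[a]$. We write tensor products over $\bR$ by juxtaposition, so $\bR_a\bR_b=\bR_{ab}$. Since each $R_\chi$ is a domain,
\begin{equation}\label{eq:orth}
\Hom(\bR_a,\bR_b)=0\quad\text{if $a\neq b$ as endomorphisms of $T$.}
\end{equation}
For a root $\a$ with reflection $s_\a$, let $\epsilon_\a$ be the sum of the $1_\chi$ with $\chi\circ\a^\vee$ trivial. Define
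\[
B_\a=\{(r,r'[s_\a])\in\bR\epsilon_\a\oplus\bR_{s_\a}\mid r-r'\in(e^{\a^\vee}-1)\bR\}.
\]
Thus $1_\chi B_\a=1_\chi\bR_{s_\a}$ when $\chi\circ\a^\vee$ is nontrivial.

\subsection{Cyclic functors}
Let $\cA$ be a full additive monoidal subcategory of the category of bimodules. Let $\cX$ be a full additive subcategory stable under tensoring with $\cA$ on both sides. A \emph{cyclic functor} is a $\L$-linear functor $M:\cX\to\L\Mod$ together with natural isomorphisms $c_{A,X}:M(AX)\isom M(XA)$, for $A\in\cA$ and $X\in\cX$, such that
\begin{equation}\label{eq:cyc}
c_{AA',X}=c_{A',XA}\circ c_{A,A'X}.
\end{equation}
Cyclic functors form a category $\Cyc(\cA,\cX)$.

\subsection{The free monodromic Hecke category}\label{ss:known}
Let $L$ be a connected reductive group over $k$, with a Frobenius $F$ over $\FF_q$ preserving a pinning. Let $T$ be its torus, $U$ and $U^-$ its standard maximal unipotent subgroups, and $W_L$ its Weyl group. Assume $\fo$ is stable under $W_L$ and $F$.

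Let $\Rep^\fo(L^F)$ be the sum of the geometric Lusztig series with parameter in $\fo$. When $\L\ne\Qlbar$, these series are the sums of blocks defined in \cite{BM}. Let $\cH_L$ be the monoidal stable category of free monodromic sheaves on $U\bs L/U$ with monodromy in $\fo$.

We use four known results. For (1)--(3) see \cite{BY,BR} and, for these coefficients and monodromies, \cite[\S2]{E-Jordan}. For (4) see \cite{E-trace,E-tilt}, and also \cite{Z}.
\begin{enumerate}
\item The standard objects $\D_w$ and the costandard objects $\nabla_w$, each summed over $\fo$, are compact, and the $\D_w$ generate. The unit is $\D_1=\nabla_1$, with endomorphism ring $\bR$. The bimodule $\Hom(\D_v,\nabla_w[n])$ is $\bR_w$ if $v=w$ and $n=0$, and is zero otherwise. We have $\D_v\star\D_w\cong\D_{vw}$ when lengths add, and $\nabla_{w^{-1}}$ is inverse to $\D_w$.

\item For a simple root $\a$ with reflection $s$, there is a tilting object $\Theta_s$ with triangles
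\[
\D_s\to\Theta_s\to\D_1\epsilon_\a,\qquad \D_1\epsilon_\a\to\Theta_s\to\nabla_s .
\]
The composite endomorphism of $\D_1\epsilon_\a$ is a unit times $e^{\a^\vee}-1$. The category $\cT_L$ of tilting objects is monoidal. It is generated by the unit and the $\Theta_s$ under convolution, sums and summands.

\item Let $\Wh_L$ be the category of free monodromic sheaves on $L/U$ that are equivariant under $U^-$ for the Artin--Schreier sheaf given by the pinning. Restriction to $T$ identifies $\Wh_L$ with the derived category $D(\bR)$. The category $\cH_L$ acts on the right, and $\D_s$ sends the module $\bR$ to a module isomorphic to $\bR$.

\item Let $\lambda:L/U\to U\bs L/U$ send $g$ to $g^{-1}F(g)$. Put $\ch_L(K)=R\Gamma_c(L/U,\lambda^*K)[d]$, where the normalizing shift $d$ depends only on $T$. The functor $\ch_L$ identifies the categorical trace of Frobenius on $\cH_L$ with $D(\Rep^\fo(L^F))$. For $K\in\cT_L$, the objects $\ch_L(K)$ are projective modules in degree zero, and they generate.
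\end{enumerate}
Let $\cS_L$ be the full subcategory of $\bR$-bimodules generated by $\bR$ and the $B_\a$, for $\a$ simple, under tensor products, sums and summands.

\begin{prop}\label{p:V}
The action on $\Wh_L$ gives a monoidal equivalence $\VV:\cT_L\isom\cS_L$. It carries $F_*$ to conjugation by $\bR_F$.
\end{prop}
\begin{proof}
By \S\ref{ss:known}(3), the action is an exact monoidal functor $\VV$ from $\cH_L$ to the derived category of $\bR$-bimodules. Left and right monodromy on $\D_s$ differ by $s$, so $\VV(\D_s)\cong\bR_s$. Hence $\VV(\D_w)\cong\VV(\nabla_w)\cong\bR_w$. In particular $\VV$ takes $\cT_L$ to bimodules in degree zero.

By \S\ref{ss:known}(2), $\VV(\Theta_s)$ embeds in $\bR\epsilon_\a\oplus\bR_s$ and surjects onto both factors. The kernel of the second projection is $(e^{\a^\vee}-1)\bR\epsilon_\a$. So $\VV(\Theta_s)$ is a fiber product over $\bR/(e^{\a^\vee}-1)$. After rescaling $\bR_s$ by a unit, it is $B_\a$.

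We now prove full faithfulness. The object $\Theta_s$ is an extension of dualizable objects, so it is dualizable. Dualizing its two triangles shows that its dual is tilting. Thus $\cT_L$ is rigid. Since $\VV$ is monoidal, it suffices to treat $\Hom(\D_1,K)$ for $K\in\cT_L$.

There is a triangle $K'\to K\to K''$, where $K'$ is a sum of objects $\D_11_\chi$ and $K''$ is filtered by objects $\nabla_w1_\chi$ with $w\ne1$. Therefore
\[
\Hom(\D_1,K)=\Hom(\D_1,K')=\Hom(\bR,\VV K')=\Hom(\bR,\VV K),
\]
where the last equality follows from \eqref{eq:orth}.

Finally, $F$ preserves the pinning. So $F_*$ acts compatibly on $\cH_L$ and $\Wh_L$, and on $\Wh_L=D(\bR)$ it is the twist by $F$.
\end{proof}

\begin{prop}\label{p:cyc}
There is an equivalence
\[
\Rep^\fo(L^F)\isom\Cyc(\cS_L,\cS_L\bR_F).
\]
It is functorial for pinned isomorphisms commuting with Frobenius. For an $F$-stable standard Levi subgroup $L'$, it carries Harish-Chandra restriction to restriction along $\cS_{L'}\subset\cS_L$, transitively in $L'$.
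\end{prop}
\begin{proof}
Every continuous $\L$-linear functor $D(\Rep^\fo(L^F))\to D(\L)$ has the form $V\otimes^{\mathbf L}_{\L L^F}(-)$ for a complex $V$. We regard right modules as left modules by inversion. This replaces $\fo$ by $\fo^{-1}$, and we label the series throughout so that $V$ has parameter in $\fo$. By \S\ref{ss:known}(4), $V$ is concentrated in degree zero exactly when the functor takes every $\ch_L(K)$, $K\in\cT_L$, to degree zero.

The categorical trace is the colimit of the twisted cyclic bar construction, whose terms are the $\cH_L^{\otimes n}$. The tilting objects are compact generators of $\cH_L$. Their morphism complexes are flat $\L$-modules in degree zero. So the continuous functors $\cH_L^{\otimes n}\to D(\L)$ taking $\cT_L^n$ to degree zero form an ordinary category, namely that of multilinear functors $\cT_L^n\to\L\Mod$.

A cosimplicial limit of ordinary categories is the category of descent data. Here a descent datum is a functor $M$ on $\cT_L$ with isomorphisms $M(K\star K')\cong M(K'\star F_*K)$ satisfying the cocycle condition. By Proposition \ref{p:V}, this is a cyclic functor on $\cS_L\bR_F$. This proves the equivalence. Functoriality holds by transport of structure.

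Let $P$ be the standard parabolic subgroup with Levi $L'$. The inclusion $\cH_{L'}\to\cH_L$ is pullback to $P$ followed by extension by zero. Restriction to $P/U=L'/(U\cap L')$ is an $\cH_{L'}$-linear functor $\Wh_L\to\Wh_{L'}$. It commutes with $F_*$ and with restriction to $T$. So $\VV$ carries $\cT_{L'}\to\cT_L$ to the inclusion $\cS_{L'}\subset\cS_L$.

The preimage under $\lambda$ of $U\bs P/U$ is the disjoint union of the translates of $P/U$, indexed by $L^F/P^F$. For $K\in\cH_{L'}$, the inclusion of the component $P/U$ thus identifies $\ch_L(K)$ with the Harish-Chandra induction of $\ch_{L'}(K)$. The cyclic isomorphisms are induced by the map $(g,h)\mapsto(h,F(g))$ on $(L/U)^2$, which preserves $(P/U)^2$. So the identification respects them. Tensoring $V$ with an induced module is tensoring its Harish-Chandra restriction with the original module, which gives the required compatibility. All these identifications come from the inclusions $P/U\subset L/U$, so they are transitive.
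\end{proof}

\section{The endoscopic datum}
This section defines the two sides of Theorem \ref{th:intro}.

\subsection{Split groups}\label{ss:split}
Fix dual lattices $X,Y$, and elements $\a_s\in X$ and $\a_s^\vee\in Y$ for $s$ in a finite set $S$, whose pairings form a generalized Cartan matrix. Let $T$ be the split torus with cocharacter lattice $Y$, and let $F$ be its Frobenius.

The real roots $\Phi=\Phi^+\sqcup\Phi^-$ are taken in the free lattice $\ZZ^S$. Each has an image in $X$ and a coroot in $Y$. The Weyl group $W$ acts on $T$ and commutes with $F$. This action need not be faithful, but it is faithful on each spherical $W_I$ and its conjugates.

For spherical $I$, let $L_I$ be the split pinned reductive group with torus $T$ and simple roots $\a_s$, $s\in I$. From now on $G$ is a group as in \S\ref{ss:groups}, with identifications $P_I/U_I=L_I^F$ compatible with the projections from standard parabolic subgroups to their Levi factors. Complete split Kac--Moody groups are of this kind \cite[Chapter 8]{Mar}. By Bruhat--Tits theory, so are split simply connected groups over a local field with residue field $\FF_q$, with $S$ the set of affine simple reflections.

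Harish-Chandra restriction preserves the $W$-orbit of a semisimple parameter. Theorem \ref{th:loc} therefore gives
\begin{equation}\label{eq:series}
\Rep^0(G)=\prod_\fo\Rep^\fo(G),\qquad\Rep^\fo(G)\cong\lim_I\Rep^\fo(L_I^F).
\end{equation}
Here $\fo$ runs over the $F$-stable $W$-orbits in $\Ch(T)$. Each orbit is finite. Fix one, and fix $\chi\in\fo$.

\subsection{Roots}\label{ss:roots}
Let $\Phi_\chi$ be the set of $\a\in\Phi$ with $\chi\circ\a^\vee$ trivial, and let $W^\circ$ be the group generated by their reflections. Let $\Pi$ be the set of $\a\in\Phi_\chi^+$ such that $s_\a$ permutes $\Phi_\chi^+-\{\a\}$. Put
\[
\Xi=\{w\in W\mid w^{-1}\Phi_\chi^+\subset\Phi^+\}.
\]
We use the following facts from \cite{Dy} and \cite[\S5.7]{MP}. The pairings between elements of $\Pi$ form a generalized Cartan matrix, possibly infinite, with Weyl group $W^\circ$. Every element of $\Phi^+_\chi$ is a sum of elements of $\Pi$. Every coset $W^\circ w$ meets $\Xi$ exactly once.

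Write $\chi_w=w^{-1}\chi$, and define
\[
\Om=\{w\in\Xi\mid\chi_w=\chi\},\qquad \fB=\{w\in\Xi\mid\chi_w=F\chi\}.
\]
Since $\Phi_{F\chi}=\Phi_\chi$, the elements of $\Om$ and $\fB$ preserve $\Phi_\chi^+$ and $\Pi$. The set $\Om$ is a group, and $\fB$ is a torsor under it on both sides. The map $w\mapsto\chi_w$ identifies $\Om\bs\Xi$ with $\fo$.

\subsection{Unipotent representations}\label{ss:unip}
For spherical $J\subset\Pi$, let $H_J$ be the pinned reductive group over $k$ with torus $T$ and simple roots $J$. Let $\b\in\fB$ have finite order, and let $\cJ_\b$ be the poset of $\b$-stable spherical subsets of $\Pi$. For $J\in\cJ_\b$, the element $\b$ acts on $H_J$ by a pinned automorphism. Its composite $\b F$ with the split Frobenius is again a Frobenius map. Define
\[
\Rep^u(H,\b)=\lim_{J\in\cJ_\b}\Rep^{u}(H_J^{\b F}),
\]
where $\Rep^u=\Rep^{\{1\}}$ is the sum of the unipotent blocks.

An element $\om\in\Om$ gives pinned isomorphisms $H_J\to H_{\om J}$. These induce equivalences $\Rep^u(H,\b)\to\Rep^u(H,\om\b\om^{-1})$, which compose according to the group law.

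Suppose a group $H_\b$ as in \S\ref{ss:groups} has the $H_J^{\b F}$ as its system of reductive quotients. Then Theorem \ref{th:loc} identifies $\Rep^u(H,\b)$ with the category of smooth unipotent representations of $H_\b$. The definition as a limit has the advantage of also making sense when $\Pi$ is infinite.

\begin{theorem}\label{th:main}
Let $\fB_{\textup{fin}}$ be the set of elements of finite order in $\fB$. There is an equivalence of $\L$-linear abelian categories
\[
\Rep^\fo(G)\isom\Bigl(\prod_{\b\in\fB_{\textup{fin}}}\Rep^u(H,\b)\Bigr)^{\Om}.
\]
It depends only on the pinnings and the additive character.
\end{theorem}

Choosing representatives for the conjugation action of $\Om$ on $\fB_{\textup{fin}}$ gives Theorem \ref{th:intro}.

\section{Gluing over the Tits cone}
In this section Theorem \ref{th:main} is proved. We write $\cS_I=\cS_{L_I}$.

\subsection{Facets}
Let $C$ be the closed fundamental chamber in $\Hom(\ZZ^S,\mathbb R)$, and let $C_I$ be its relatively open face with stabilizer $W_I$. A \emph{facet} is a set $wC_I$ with $I$ spherical. The union of the facets is the interior of the Tits cone. It is convex, and the walls are locally finite in it \cite[\S2.6]{AB}. An element of $W$ that stabilizes a facet fixes it pointwise.

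Let $D$ be the convex subset of this interior on which all $\a\in\Pi$ are nonnegative. Its facets are the $wC_I$ with $w\in\Xi$, and it is stable under $\Om$ and $\fB$. For a facet $f\subset D$, let $J(f)$ be the set of $\a\in\Pi$ vanishing on $f$. This set is spherical.

For spherical $J\subset\Pi$, let $\cA_J$ be the category of $R_\chi$-bimodules generated by $R_\chi$ and the $1_\chi B_\a$, $\a\in J$, under tensor products, sums and summands. The next lemma is a form of the block decomposition in \cite[\S4]{LY}.

\begin{lemma}\label{l:blocks}
Let $w,w'\in\Xi$, and put $f=wC_I$ and $f'=w'C_I$. Then
\begin{align}
\bR_w\,(1_{\chi_w}\cS_I1_{\chi_{w'}})\,\bR_{w'}^{-1}&=\bigoplus_{\om\in\Om,\ \om f'=f}\cA_{J(f)}\bR_\om,\label{eq:bl1}\\
\bR_w\,(1_{\chi_w}\cS_I\bR_F1_{\chi_w})\,\bR_w^{-1}&=\bigoplus_{\b\in\fB,\ \b f=f}\cA_{J(f)}\bR_{\b F}.\label{eq:bl2}
\end{align}
There are no nonzero morphisms between distinct summands.
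\end{lemma}
\begin{proof}
Let $v\in\Xi\cap wW_I$ and $s\in I$, and put $\a=v\a_s$. There are two cases.
\begin{enumerate}
\item[(a)] If $\a\in\Phi_\chi$, then $\a\in J(f)$ and $1_\chi\bR_vB_{\a_s}=1_\chi B_\a\bR_v$.
\item[(b)] Otherwise $vs\in\Xi$ and $1_\chi\bR_vB_{\a_s}=1_\chi\bR_{vs}$.
\end{enumerate}
So the product of $1_\chi\bR_w$ with a word in the generators of $\cS_I$ has the form $A\bR_v$, with $A\in\cA_{J(f)}$ and $v\in\Xi\cap wW_I$. It survives multiplication by $1_{\chi_{w'}}$ exactly when $v=\om w'$ for some $\om\in\Om$, and then $\om f'=f$. This gives one inclusion in \eqref{eq:bl1}, at the level of generators.

Conversely, a minimal gallery between two chambers indexed by $\Xi\cap wW_I$ crosses no wall of $\Phi_\chi$. So steps of type (b) connect all the elements of $\Xi\cap wW_I$. For $\a\in J(f)$, a minimal gallery from $wC$ to $s_\a wC$ crosses exactly one wall of $\Phi_\chi$, namely that of $\a$. So $\a$ occurs in a step of type (a). Hence every word in the $1_\chi B_\a$, $\a\in J(f)$, followed by any $\bR_\om$ with $\om f'=f$, arises on the left side.

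The summand indexed by $\om$ is generated by bimodules filtered by the $1_\chi\bR_v$ with $v\in W_{J(f)}\,\om$. These cosets are disjoint. They all lie in one coset of the stabilizer of $f$, which acts faithfully on $T$. By \eqref{eq:orth} the summands are orthogonal. In particular their sum is closed under direct summands, and \eqref{eq:bl1} follows.

For \eqref{eq:bl2}, choose $\b_0\in\fB$. Since $F\chi_w=\chi_{\b_0w}$, we can apply \eqref{eq:bl1} with $w'=\b_0w$ and put $\b=\om\b_0$.
\end{proof}

For $\b\in\fB_{\textup{fin}}$ and $J\in\cJ_\b$, put $\cC_{\b,J}=\Cyc(\cA_J,\cA_J\bR_{\b F})$. The group $\Om$ permutes these categories through $X\mapsto{}^\om X=\bR_\om X\bR_\om^{-1}$. Note that any $\b$ fixing a facet has finite order.

\begin{lemma}\label{l:unfold}
There is an equivalence
\[
\Cyc(\cS_I,\cS_I\bR_F)\isom\Bigl(\prod_{(\b,f)}\cC_{\b,J(f)}\Bigr)^\Om,
\]
where $\b\in\fB$ and $f\subset D$ is a facet of type $I$ fixed by $\b$. For $I\subset I'$, restriction on the left corresponds to restricting to $(\b,f)$ the component at $(\b,f')$, where $f'$ is the face of $f$ of type $I'$. This correspondence is transitive.
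\end{lemma}
\begin{proof}
Make $\Xi$ into a groupoid, in which an arrow $w'\to w$ is an element $\om\in\Om$ with $\om w'C_I=wC_I$. This groupoid is equivalent to the action groupoid of $\Om$ on the facets of type $I$ in $D$. To an arrow attach the bimodule
\[
E=1_{\chi_w}\bR_{w^{-1}\om w'}.
\]
It belongs to $\cS_I$ by \eqref{eq:bl1}, and composition of arrows corresponds to tensor product. Write $X^w=\bR_w^{-1}X\bR_w$, so that
\begin{equation}\label{eq:comm}
E\,X^{w'}=({}^\om X)^w\,E .
\end{equation}

Let $(M,c)$ be a cyclic functor. For $\b$ fixing $f=wC_I$, put $N_{\b,w}(X)=M(X^w)$. With the maps $c_{A^w,X^w}$, this is an object of $\cC_{\b,J(f)}$. For an arrow $\om:w'\to w$ and $\b$ fixing $w'C_I$, the map $c_{E,X^{w'}E^{-1}}$ is an isomorphism
\[
N_{\om\b\om^{-1},w}({}^\om X)\isom N_{\b,w'}(X).
\]
By \eqref{eq:cyc}, these isomorphisms are compatible with composition of arrows. Applying \eqref{eq:cyc} to the two sides of \eqref{eq:comm}, with $X\in\cA_{J(w'C_I)}$, shows that they are morphisms of cyclic functors. This defines the functor.

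To invert it, restrict to a set of representatives for $\Om\bs\Xi=\fo$. They span an equivalent subgroupoid. A cyclic functor vanishes on $1_{\chi'}\cS_I\bR_F1_{\chi''}$ for $\chi'\ne\chi''$, as one sees by taking $A=1_{\chi'}\bR$. By \eqref{eq:bl2}, giving $M$ is therefore the same as giving the functors $N_{\b,w}$ for the representatives $w$.

By \eqref{eq:bl1}, each object of $\cS_I$ is canonically a sum of objects $A^wE$ indexed by the arrows. Suppose we are given the maps $c_{A^w}$ and $c_E$, where we omit the second subscript. Then \eqref{eq:cyc} forces $c_{A^wE}=c_Ec_{A^w}$. This definition satisfies \eqref{eq:cyc}. Indeed, for the product of $A^wE$ and $A'^{w'}E'$ it gives
\[
c_{EE'}\,c_{(A\,{}^\om\!A')^w}=c_{E'}\,c_E\,c_{({}^\om\!A')^w}\,c_{A^w}=c_{E'}\,c_{A'^{w'}}\,c_E\,c_{A^w},
\]
because $c_E$ is a morphism of cyclic functors. So the functor is an equivalence.

As $I$ grows, the groupoid only acquires more arrows, and the formulas for $N_{\b,w}$ and $E$ do not change. This gives the last two assertions.
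\end{proof}

Fix $\b\in\fB_{\textup{fin}}$. Let $\mathcal F_\b$ be the set of facets of $D$ fixed by $\b$, with $f\le f'$ if $f'$ is a face of $f$. Then $f\mapsto J(f)$ is an order-preserving map $\mathcal F_\b\to\cJ_\b$.

\begin{lemma}\label{l:cofinal}
Pullback along this map is an equivalence
\[
\lim_{J\in\cJ_\b}\cC_{\b,J}\isom\lim_{f\in\mathcal F_\b}\cC_{\b,J(f)} .
\]
\end{lemma}
\begin{proof}
By the cofinality criterion \cite[Theorem 4.1.3.1]{HTT}, it suffices to show that for each $J\in\cJ_\b$ the poset $\mathcal F=\{f\in\mathcal F_\b\mid J(f)\supset J\}$ is weakly contractible. The union of its facets is the convex set $Z$ of points of $D$ fixed by $\b$ and by $W_J$.

We check that $Z$ is nonempty. Take a point of $D$ and average it over $W_J$. The result is in the interior of the Tits cone, and it is annihilated by $J$. It lies in $D$, because $W_J$ sends $\Pi-J$ into $\Phi_\chi^+$. Now average over the finite group generated by $\b$. Since $\b$ preserves $D$ and $J$, this gives a point of $Z$.

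Give $\mathcal F$ the topology whose open sets are the downward closed sets, and send each point of $Z$ to its facet. The preimage of $\mathcal F_{\le f}$ consists of the points of $Z$ that lie strictly on the same side as $f$ of every wall not containing $f$. This set is nonempty and convex. It is open in $Z$ by local finiteness of the walls. By McCord's theorem \cite[Theorem 6]{Mc}, the map $Z\to\mathcal F$ is a weak homotopy equivalence. Since $Z$ is contractible, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Applying in turn \eqref{eq:series}, Proposition \ref{p:cyc}, Lemma \ref{l:unfold} and Lemma \ref{l:cofinal}, we get
\[
\Rep^\fo(G)\cong\lim_I\Cyc(\cS_I,\cS_I\bR_F)
\cong\Bigl(\prod_{\b\in\fB_{\textup{fin}}}\lim_{f\in\mathcal F_\b}\cC_{\b,J(f)}\Bigr)^\Om
\cong\Bigl(\prod_{\b\in\fB_{\textup{fin}}}\lim_{J\in\cJ_\b}\cC_{\b,J}\Bigr)^\Om .
\]
The last step uses that $f\mapsto J(f)$ is $\Om$-equivariant.

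Twisting by $\chi$ identifies $R_\chi$ with $R_1$. This identification commutes with $W^\circ$, $\Om$ and $\b F$, since all of them fix $\chi$. It also preserves $e^{\a^\vee}$ for $\a\in\Phi_\chi$. So it identifies $\cA_J$ with the category $\cS_{H_J}$ formed for the parameter set $\{1\}$.

Proposition \ref{p:cyc}, applied to $H_J$ with the Frobenius $\b F$, now gives $\cC_{\b,J}\cong\Rep^u(H_J^{\b F})$. These equivalences are compatible with inclusions of subsets $J$ and with the pinned isomorphisms defined by $\Om$. Substituting them in the last term above proves the theorem. \qed

\section{Application to Hecke algebras}
In this section $\L=\Qlbar$. We compute the right side of Theorem \ref{th:main}, in the manner of \cite{L-padic}.

\subsection{Cuspidal pairs}\label{ss:cusp}
Let $\b\in\fB_{\textup{fin}}$ and $J\in\cJ_\b$. Let $\sigma$ be an irreducible cuspidal unipotent representation of $H_J^{\b F}$. Let $S_J$ be the set of $\b$-orbits $a\subset\Pi-J$ such that $J\cup a$ is spherical. We recall Lusztig's results on such pairs (\cite[\S5]{L-Cox}, \cite[Chapter 8]{L-book}).
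\begin{enumerate}
\item For $a\in S_J$, the Harish-Chandra induction of $\sigma$ to $H_{J\cup a}^{\b F}$ has two irreducible summands. Their dimensions have ratio $q^{n_a}$ for an integer $n_a\ge1$. Let $T_a$ be the endomorphism acting by $q^{n_a}$ on the smaller summand and by $-1$ on the larger.
\item Let $J\subset J'\in\cJ_\b$. No other standard cuspidal pair of $H_{J'}^{\b F}$ is conjugate to $(J,\sigma)$. The elements $w_{J\cup a}w_J$, for $a\subset J'-J$, are the Coxeter generators of a finite group. The endomorphism algebra of the induction of $\sigma$ to $H_{J'}^{\b F}$ is the Iwahori--Hecke algebra of this group, with generators induced from the $T_a$.
\end{enumerate}
Let $\mathbf H_J$ be the algebra with generators $T_a$, $a\in S_J$, and the following relations. First, $(T_a+1)(T_a-q^{n_a})=0$. Second, whenever $J\cup a\cup a'$ is spherical, $T_a$ and $T_{a'}$ satisfy the braid relation given by (2). This is the Iwahori--Hecke algebra of a Coxeter group with generating set $S_J$. The stabilizer $\Gamma$ of $(\b,J,\sigma)$ in $\Om$ acts on it by permuting the generators.

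\begin{lemma}\label{l:ext}
The representation $\sigma$ extends to $H_J^{\b F}\rtimes\Gamma$.
\end{lemma}
\begin{proof}
Unipotent representations are pulled back from the adjoint group, so we may assume $H_J$ is adjoint. Then $H_J^{\b F}$ is a product of adjoint groups of simple type over extensions of $\FF_q$, and $\Gamma$ permutes the factors. By tensor induction it suffices to treat one factor and its stabilizer. This stabilizer acts by graph and field automorphisms.

Suppose the factor has an associated simple group of Lie type. The restriction of $\sigma$ to that group is irreducible, and by \cite[Theorem 2.4]{Ma} it extends to its inertia group in the automorphism group. The resulting intertwining operators are unique up to scalars. So they also intertwine the action of the adjoint group, and give the required extension.

The remaining factors have type $A_1(2)$, $A_1(3)$, ${}^2A_2(2)$, $B_2(2)$ or $G_2(2)$. In these cases the stabilizer acts through a cyclic group, so $\sigma$ extends.
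\end{proof}

\begin{theorem}\label{th:Hecke}
There is an equivalence
\[
\Rep^\fo(G)\cong\prod_{(\b,J,\sigma)}(\mathbf H_J\rtimes\Gamma)\Mod,
\]
where the product runs over the $\Om$-orbits of triples as in \S\ref{ss:cusp}.
\end{theorem}
\begin{proof}
Fix $\b$ and $J'\in\cJ_\b$. For $J\subset J'$, let $\mathbf H_{J,J'}$ be the finite-dimensional Hecke algebra in \S\ref{ss:cusp}(2). We identify it with its opposite by fixing the generators. Harish-Chandra theory and \S\ref{ss:cusp}(2) give
\[
\Rep^u(H_{J'}^{\b F})\isom\prod_{(J,\sigma),\ J\subset J'}\mathbf H_{J,J'}\Mod,\qquad V\mapsto\Hom(\sigma,V_J),
\]
where $V_J$ is the Harish-Chandra restriction of $V$. Restriction to $J''\subset J'$ drops the factors with $J\not\subset J''$, and restricts the others to $\mathbf H_{J,J''}$.

An object of $\Rep^u(H,\b)$ is therefore a vector space for each pair $(J,\sigma)$, with compatible actions of all the $\mathbf H_{J,J'}$. Each defining relation of these algebras involves at most two generators. So such a compatible family of actions is the same as an action of $\mathbf H_J$.

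Now take $\Om$-equivariant objects and use Theorem \ref{th:main}. We get one factor for each orbit of triples, equivariant under its stabilizer $\Gamma$. Choose an extension of $\sigma$ as in Lemma \ref{l:ext}. An equivariant structure is then a linear action of $\Gamma$ on $\Hom(\sigma,V_J)$ compatible with its action on the operators $T_a$. These operators are defined intrinsically in \S\ref{ss:cusp}(1), so $\gamma\in\Gamma$ carries $T_a$ to $T_{\gamma a}$. This is precisely a module over $\mathbf H_J\rtimes\Gamma$.
\end{proof}

\begin{remark}
The irreducible depth zero representations of $G$ are thus parametrized by the orbits $\fo$, the $\Om$-orbits of triples $(\b,J,\sigma)$, and the simple modules over $\mathbf H_J\rtimes\Gamma$. No cocycle appears in these algebras. They may be decomposable, so a factor in Theorem \ref{th:Hecke} can consist of several blocks.
\end{remark}

\begin{exam}\label{ex:free}
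Suppose $q$ is odd, the simple coroots form a basis of $Y$, and all entries of the Cartan matrix are even and nonzero. Then $W$ is the free product of $|S|$ groups of order two. It fixes every $\chi$ of order two.

If $\chi$ is nontrivial on every simple coroot, then $\Phi_\chi$ is empty and $\Om=\fB=W$. The conjugacy classes of finite order are represented by $1$ and the simple reflections. Hence
\[
\Rep^{\fo}(G)\cong\Rep(W)\times\prod_{s\in S}\Rep(\ZZ/2\ZZ).
\]
For $|S|\ge3$, the group $W$ contains a nonabelian free subgroup of finite index. The same computation for $\mathrm{SL}_2$ over a local field gives the ramified quadratic principal series and four supercuspidal representations.

If instead $\chi$ is trivial on exactly one simple coroot $\a_s^\vee$, then $\Om=W_{S-\{s\}}$ and $\Pi=\Om\a_s$. For $|S|\ge3$ the endoscopic datum then has infinite rank.
\end{exam}

\end{document}
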